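\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ur}{\mathbf{1}_{\mathrm{ur}}}
\newcommand{\ram}{\mathbf{1}_{\mathrm{ram}}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\re}{Re}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem*}{Remark}

\subjclass[2020]{Primary 11M50, 11R16; Secondary 11M41, 11N35, 11R42}
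\keywords{Cubic field, one-level density, large sieve, Shintani zeta function}
\title[Low-lying zeros for cubic fields]{Twisted Shintani zeta functions and the unconditional one-level density for cubic fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Dedekind zeta functions of cubic fields, ordered by discriminant, form a family whose zeros near the central point are expected to follow the symplectic law of Katz and Sarnak. Without unproved hypotheses, the one-level density was known for test functions with Fourier support in $(-2/5,2/5)$. We extend the support to $(-8/11,8/11)$, and prove a large sieve inequality for cubic fields of discriminant up to $X$ that is essentially optimal for sums of length up to $X^{3/8}$.
\end{abstract}

\maketitle

\section{Introduction}
\subsection{Overview}
Each cubic field $K$ has a two-dimensional Artin representation $\rho_K$, of conductor $|D_K|$, with entire $L$-function
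\[
L(s,\rho_K)=\frac{\zeta_K(s)}{\zeta(s)}=\sum_{n\ge1}\frac{\lambda_K(n)}{n^s}.
\]
These are the simplest non-abelian counterparts of the quadratic Dirichlet $L$-functions. Write their nontrivial zeros as $\frac12+i\gamma_K$, where $\gamma_K$ is allowed to be complex. Let $\cF$ be the set of cubic fields with a given sign of discriminant and with completions of prescribed types at finitely many primes, possibly none. Fix a nonzero $\Psi\ge0$ in $C_c^\infty(\R_{>0})$ and an even Schwartz function $\Phi$ whose Fourier transform $\hat\Phi(y)=\int\Phi(x)e^{-2\pi ixy}\,dx$ has compact support. The one-level density is
\begin{equation}
\label{eqn:density}
\cD(X;\Phi):=\Big(\sum_{K\in\cF}\Psi\Big(\frac{|D_K|}{X}\Big)\Big)^{-1}
\sum_{K\in\cF}\Psi\Big(\frac{|D_K|}{X}\Big)\sum_{\gamma_K}\Phi\Big(\frac{\gamma_K\log X}{2\pi}\Big).
\end{equation}
The Katz--Sarnak heuristics \cite{KS,SST1} predict that it tends to $\hat\Phi(0)-\frac12\int_{-1}^1\hat\Phi$.

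Progress on this prediction is measured by the interval $(-\sigma,\sigma)$ in which $\hat\Phi$ may be supported. Yang \cite{Yang} obtained $\sigma=1/50$. Cho and Kim \cite{CK} and Shankar, S\"odergren, and Templier \cite{SST1} obtained $4/41$; for lower-order terms, see \cite{CFLS}. The best unconditional result we know of is $\sigma=2/5$, proved in \cite[Theorem 5]{SST} when the fields of $\cF$ are inert at a fixed prime. Assuming the generalized Riemann hypothesis (GRH) for quadratic and cubic fields, Ahlquist \cite[Theorems 1.12 and 1.13]{Ahl} recently reached $\sigma=1$ and deduced that $\zeta_K(\frac12)\ne0$ for at least $75\%$ of cubic fields.

We address the problem of passing $2/5$ without GRH, and prove two results. Theorem \ref{thm:main} establishes the prediction with
\[
\sigma=8/11
\]
for every $\cF$, with no inert prime required. Theorem \ref{thm:sieve}, on which it rests, is the large sieve inequality
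\[
\sum_{|D_K|\le X}\Big|\sum_{n\le N}a_n\lambda_K(n)\Big|^2\ll (XN)^\eps\big(X+X^{1/2}N^{4/3}\big)\sum_{n\le N}|a_n|^2
\]
for arbitrary $a_n$ supported on squarefree integers. No zero-free half-plane, such as that of \cite{Liu}, is used. We do not reach the conditional range $\sigma=1$, and the prediction for unrestricted support remains open.

\subsection{Twisted series}
The origin of the exponents is easiest to see from Shintani's zeta function of cubic rings. By the explicit formula, one has to average $\lambda_K(p)$ over $K$ and over primes $p\le X^\sigma$. For squarefree $m$, the coefficient $\lambda_K(m)$ extends to a function $\lambda_m$ on cubic rings, and its smooth sum over rings is known with error $O(m^{1+\eps})$ \cite{SST}. This estimate stops at $\sigma=2/3$ even before one sieves for maximal orders, and it gives orthogonality of the $\lambda_n$ only for $n\le X^{1/3}$.

To go further we use the structure of the error. The zeta function twisted by $\lambda_m$ has a functional equation that exchanges discriminants of size $Y$ with discriminants of size $m^2/Y$ and returns the same twist. This is a reflection identity of the kind found by Ohno \cite{Ohno} and Nakagawa \cite{Nak}. We derive it by O'Dorney's method \cite{OD} of Poisson summation on Galois cohomology, and claim no novelty for the reflection itself. The new step is to estimate the reflected sum by high moments, which come from the Rankin--Selberg large sieve of Duke and Kowalski \cite{DK,BTZ}. This gives orthogonality for $n\le X^{3/8}$. For longer sums we replace each field by many of its orders, in the way that Heath-Brown \cite{HB95} and Li \cite{Li} enlarge a family of quadratic characters by square factors. A second use of the functional equation reduces the one-level density to prime sums for fields of discriminant at most $X^{(1+2\sigma)/3}$, which the two large sieves control.

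Section \ref{sec:prelim} collects the facts we need about cubic rings and their local generating series. Section \ref{sec:GFE} derives the functional equation and the resulting summation formula. Section \ref{sec:sieve} proves the large sieve. Section \ref{sec:support} computes the one-level density and closes with two examples.

\section{Preliminaries}
\label{sec:prelim}
The letters $p$ and $\ell$ denote primes, $K$ a cubic field, and $A$ an \'etale cubic algebra. Fields, algebras, and rings are counted up to isomorphism. The number $\eps>0$ is arbitrarily small and may change from line to line. Implied constants may depend on $\eps$, $\Psi$, $\Phi$, and the fixed local conditions. The Mellin transform is $\tilde\Psi(s)=\int_0^\infty\Psi(x)x^{s-1}\,dx$. For a sequence $a=(a_n)$ we write $\|a\|$ for its Euclidean norm and $a^{(v)}$ for the sequence $(a_{vn})_n$. If $a$ is supported on $n\le N$, the divisor bound gives
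\begin{equation}
\label{eqn:div}
\sum_v\|a^{(v)}\|^2\ll N^\eps\|a\|^2 .
\end{equation}

\subsection{Cubic fields and cubic rings}
We define $\lambda_A(n)$ for all $A$ as the coefficients of $\zeta_A(s)/\zeta(s)$, and call $A$ reducible if it is not a field. There are $O(Z)$ cubic fields with $|D_K|\le Z$, of which $O(Z^{1/2})$ are cyclic, and the normalizing sum in \eqref{eqn:density} is $\asymp X$ \cite{DH,BST}. For squarefree $h$, the number of these fields that are totally ramified at every prime dividing $h$ is $O(Zh^{-2+\eps})$ \cite{BBP}. Let $h_{K,g}$ be the product of the primes dividing $g$ that are totally ramified in $K$. Then
\begin{equation}
\label{eqn:unif}
\sum_{|D_K|\le Z}h_{K,g}^{4/3}\ll Zg^\eps .
\end{equation}

Let $V$ be the space of binary cubic forms $f=f_0x^3+f_1x^2y+f_2xy^2+f_3y^3$, with the action $\gamma f=(\det\gamma)^{-1}f((x,y)\gamma)$ of $\GL_2$. Over $\Z$ or $\Z_\ell$, the Delone--Faddeev correspondence identifies orbits with cubic rings $R$ and stabilizers with automorphism groups, and it preserves discriminants \cite{BST}. Put
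\[
\lambda_\ell(R)=\lambda_\ell(f):=\#\{x\in\mathbb P^1(\F_\ell):f(x)=0\}-1,
\]
and $\lambda_m=\prod_{\ell\mid m}\lambda_\ell$ for squarefree $m$. If $R\subset A$ is maximal at $\ell$, then $\lambda_\ell(R)=\lambda_A(\ell)$. We have $|\lambda_\ell(f)|\le2$ unless $f=\ell f'$. In that case $\lambda_\ell(f)=\ell$, and $R=\Z+\ell R'$ has index $\ell^2$ in the ring $R'$ of $f'$.

We use the following counts from \cite[Propositions 15 and 16]{BST}. The ring $R$ has $1+\lambda_\ell(R)$ subrings of index $\ell$. The number of rings containing $R$ with index $\ell$ is $1+\lambda_\ell(R')$ if $R=\Z+\ell R'$, is $0$ if $R$ is maximal at $\ell$, and is $1$ otherwise.

\subsection{Local series}
Let $A$ be an \'etale cubic algebra over $\Q_\ell$ and put $u=\ell^{-2s}$. For a function $\phi$ on cubic rings over $\Z_\ell$, define
\[
\eta_\ell(A,\phi):=\sum_{R\subset\mathcal O_A}\phi(R)\,u^{v_\ell([\mathcal O_A:R])},
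\]
where $R$ runs over all orders. We abbreviate $\eta_\ell=\eta_\ell(A,1)$ and $\eta_\ell'=\eta_\ell(A,\lambda_\ell)$. Let $\cC$ be the set of forms that are congruent modulo $\ell$ to a multiple, possibly zero, of the cube of a linear form. Write $\lambda=\lambda_\ell(\mathcal O_A)$, let $\delta$ be $1$ if $A$ is unramified and $0$ otherwise, and set $\kappa=(1-u)^{-1}(1-\ell u^3)^{-1}$.

\begin{lem}
\label{lem:local}
We have
\begin{gather}
\label{eqn:eta}
\eta_\ell=\kappa\,(1+\lambda u+\delta u^2),\qquad \eta'_\ell=\kappa\,(\lambda+\delta u+\ell u^2),\\
\label{eqn:switch}
(1-u)(\eta_\ell-u\eta_\ell')=1,
\end{gather}
and
\[
\eta_\ell(A,\mathbf 1_\cC)=\begin{cases}
\kappa\, u^2(1+\ell u+\ell\lambda u^2)&\text{if $A$ is unramified},\\
\kappa\, u(1+\ell u^2)&\text{if $A$ is partially ramified},\\
\kappa&\text{if $A$ is totally ramified}.
\end{cases}
\]
\end{lem}

\begin{proof}
Datskovsky and Wright \cite[Theorem 6.1]{DW} show that
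\[
\eta_\ell=(1-u^2)^{-1}(1-\ell u^3)^{-1}\prod_{\mathfrak p}(1+u^{\deg\mathfrak p}),
\]
where $\mathfrak p$ runs over the maximal ideals of $\mathcal O_A$. For each of the five splitting types this is the stated formula.

Next count pairs of orders $R_1\subset R_2$ of relative index $\ell$, weighted by the index of $R_1$ in $\mathcal O_A$. Summing over $R_2$ and over $R_1$ gives, respectively, the two sides of
\[
u(\eta_\ell+\eta'_\ell)=(\eta_\ell-1-u^2\eta_\ell)+u^2(\eta_\ell+\eta'_\ell).
\]
This is \eqref{eqn:switch}, the switching argument of \cite{BST}, and it determines $\eta_\ell'$.

Finally, an order lies outside $\cC$ exactly when it is the maximal order of the unramified cubic field or the product of $\Z_\ell$ and a quadratic order. A quadratic algebra has one order of each index $\ell^j$. Hence the orders outside $\cC$ contribute $1+(1+\lambda)u/(1-u)$, $1/(1-u)$, and $0$ in the three cases. Subtract these from $\eta_\ell$.
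\end{proof}

For a global algebra these series are evaluated at $A\otimes\Q_\ell$. For squarefree $m$ prime to $6$, put $\lambda_K(m;s):=\prod_{\ell\mid m}\eta_\ell'/\eta_\ell$. By \eqref{eqn:eta}, this is holomorphic for $\re s\ge\frac12$, where
\begin{equation}
\label{eqn:close}
\lambda_K(\ell;s)=\lambda_K(\ell)+O(1/\ell).
\end{equation}

\subsection{Shintani zeta functions}
A \emph{weight} is a product $\phi=\prod_\ell\phi_\ell$ of locally constant, $\GL_2(\Z_\ell)$-invariant functions on $V(\Z_\ell)$, almost all equal to $1$. For $\re s>1$ define
\begin{equation}
\label{eqn:xi}
\xi^\pm(s,\phi):=\sum_{\pm\disc R>0}\frac{\phi(R)}{|\Aut R|\,|\disc R|^s}
=\sum_{\pm D_A>0}\frac{\prod_\ell\eta_\ell(A,\phi_\ell)}{|\Aut A|\,|D_A|^s}.
\end{equation}
The lattice dual to $V(\Z)$ under $[f,f^*]=f_3f_0^*-\frac13f_2f_1^*+\frac13f_1f_2^*-f_0f_3^*$ consists of the integral forms with $3\mid f_1^*,f_2^*$. If $\phi$ is defined modulo $n$, put
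\[
\hat\phi(f^*)=n^{-4}\sum_{f\in V(\Z/n\Z)}\phi(f)e^{2\pi i[f,f^*]/n}
\]
on this lattice, and extend $\hat\phi$ by zero to $V(\Z)$. Invariant functions are invariant under multiplication by units. Hence $\hat\phi$ is again a weight, and its local factors are the transforms of the $\phi_\ell$.

The following theorem is due to Shintani \cite{Shi} for $\phi=1$. For general $\phi$ see \cite{DW,TT} and \cite[Section 5]{SST}; the densities in (2) also appear in \cite{BST}.

\begin{thm}
\label{thm:shintani}
Let $\phi$ be a weight defined modulo $n$.
\begin{enumerate}
\item The functions $\xi^\pm(s,\phi)$ are holomorphic apart from at most simple poles at $1$ and $5/6$, and have polynomial growth in vertical strips.
\item The residue at $5/6$ is a constant depending only on the sign, times
\[
\prod_\ell\mathfrak c_\ell(\phi_\ell),\qquad
\mathfrak c_\ell(\phi_\ell)=(1-\ell^{-1/3})\sum_{j\ge0}\ell^{-j/3}\,\mathbb E\big(\phi_\ell\mid v_\ell(f_0)=j\big),
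\]
where $\mathbb E$ is the mean for Haar measure on $V(\Z_\ell)$.
\item We have
\[
\begin{pmatrix}\xi^+(1-s,\phi)\\ \xi^-(1-s,\phi)\end{pmatrix}
=n^{4s}\,G(s)\begin{pmatrix}\xi^+(s,\hat\phi)\\ \xi^-(s,\hat\phi)\end{pmatrix},
\]
where
\[
G(s)=\frac{3^{6s-2}}{2\pi^{4s}}\Gamma(s)^2\Gamma(s-\tfrac16)\Gamma(s+\tfrac16)
\begin{pmatrix}\sin2\pi s&\sin\pi s\\3\sin\pi s&\sin2\pi s\end{pmatrix}.
\]
\end{enumerate}
\end{thm}

We need only that $G$ is holomorphic and of polynomial growth in $\frac12\le\re s\le2$, and that $G(1)=0$. We also use Davenport's count with congruence conditions \cite{DH,BST}. For a fixed weight $\phi$, as $Y\to\infty$,
\begin{equation}
\label{eqn:davenport}
\sum_{\substack{R\text{ a domain}\\ \pm\disc R>0}}\frac{\phi(R)}{|\Aut R|}\Psi\Big(\frac{|\disc R|}{Y}\Big)
=\Big(C^\pm\tilde\Psi(1)\prod_\ell\mathbb E(\phi_\ell)+o(1)\Big)Y,
\end{equation}
with absolute constants $C^\pm$.

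\subsection{Galois cohomology}
Let $d$ be $1$ or a fundamental discriminant, and let $\cM_d$ be $\Z/3\Z$ with Galois action by the quadratic character $\chi_d$. A class $\alpha\in H^1(\Q,\cM_d)$ is a torsor, and so gives a cubic algebra $A_\alpha$ of discriminant $d\,\ff_\alpha^2$ with $\ff_\alpha\in\Z_{>0}$. Every cubic algebra whose discriminant lies in the square class of $d$ comes from a unique pair $\pm\alpha$, and for any function $F$ of such algebras,
\begin{equation}
\label{eqn:torsor}
\sum_A\frac{F(A)}{|\Aut A|}=\frac1{2|H^0(\Q,\cM_d)|}\sum_\alpha F(A_\alpha).
\end{equation}
The Tate dual of $\cM_d$ is $\cM_{d^*}$, where $d^*$ is the discriminant of $\Q(\sqrt{-3d})$. For a function $W_\ell$ on $H^1(\Q_\ell,\cM_d)$, define
\[
\widehat W_\ell(\beta)=\frac1{|H^0(\Q_\ell,\cM_d)|}\sum_\alpha W_\ell(\alpha)\langle\alpha,\beta\rangle,
\qquad\beta\in H^1(\Q_\ell,\cM_{d^*}),
\]
using the local Tate pairing with values in the complex cube roots of unity. Write $\ur$ for the indicator function of the unramified classes and $\ram=1-\ur$. Poitou--Tate duality gives the following Poisson formula \cite{OD}.

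\begin{thm}
\label{thm:poisson}
If $W_\ell=\ur$ for almost all $\ell$, then
\[
\frac1{|H^0(\Q,\cM_d)|}\sum_{\alpha}\prod_\ell W_\ell(\alpha)
=\frac1{|H^0(\R,\cM_d)|\,|H^0(\Q,\cM_{d^*})|}\sum_{\beta}\prod_\ell\widehat W_\ell(\beta),
\]
where $\alpha$ runs over $H^1(\Q,\cM_d)$ and $\beta$ over $H^1(\Q,\cM_{d^*})$.
\end{thm}

\section{Global Functional Equations}
\label{sec:GFE}
Fix a sign, a finite set $S$ of primes containing $2$ and $3$, and a weight $\phi_S=\prod_{\ell\in S}\phi_\ell$. Let $m$ and $g$ be coprime squarefree integers with no prime factor in $S$, and put
\[
\xi(s;m,g):=\xi^\pm(s,\phi_S\lambda_m\lambda_g^2),\qquad M=mg\prod_{\ell\in S}\ell .
\]
The factor $\lambda_g^2$ is included because it arises when a square is expanded in the large sieve.

\begin{prop}
\label{prop:fe}
For $\re s>1$,
\begin{equation}
\label{eqn:fe}
\xi(1-s;m,g)=(mg^2)^{2s-1}\sum_A\frac{G_A(s)}{|\Aut A|\,|D_A|^s}\prod_\ell\eta_\ell^*(A).
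\end{equation}
Here $G_A$ is a constant multiple of an entry of $G$, and depends on $A$ only through the sign of $D_A$. The factor $\eta_\ell^*(A)$ depends on $A$ only through $A\otimes\Q_\ell$, and on $m,g$ only through which of the following cases holds. It is holomorphic in $\frac12\le\re s\le2$, where it satisfies:
\begin{enumerate}
\item $\eta_\ell^*=\eta_\ell$ if $\ell\nmid M$;
\item $\eta_\ell^*=\eta'_\ell$ if $\ell\mid m$;
\item if $\ell\mid g$, then $\eta_\ell^*\ll\ell$ when $A$ is totally ramified at $\ell$, and $\eta^*_\ell\ll1$ otherwise;
\item $\eta_\ell^*\ll1$ if $\ell\in S$.
\end{enumerate}
\end{prop}

The proof applies two Fourier transforms in succession, one on forms and one on cohomology classes. After proving the proposition we remove the reducible algebras from both sides, which leaves a summation formula for fields.

\subsection{Local transforms}
Let $\ell\ge5$. The function $1+\lambda_\ell$ is the sum of the indicator functions of the hyperplanes $f(x)=0$, for $x\in\mathbb P^1(\F_\ell)$. The annihilator of such a hyperplane is the line spanned by the cube of a linear form. Therefore
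\begin{equation}
\label{eqn:hat1}
\hat\lambda_\ell=\ell^{-1}\mathbf 1_\cC .
\end{equation}
Similarly $\lambda_\ell^2+\lambda_\ell$ counts ordered pairs of distinct roots. Its transform at $f^*$ is $\ell^{-2}$ times the number of ordered pairs of distinct lines of cubes whose span contains $f^*$. Any four of these lines are independent. A nonsingular form is a combination of the cubes of the two factors of its Hessian, which has discriminant $-3\disc f^*$. It follows that
\begin{equation}
\label{eqn:hat2}
\widehat{\lambda_\ell^2}(f^*)=\begin{cases}
1&\text{if }f^*\equiv0,\\
\ell^{-1}&\text{if }f^*\in\cC,\ f^*\not\equiv0,\\
\ell^{-2}\big(1+\big(\frac{-3\disc f^*}{\ell}\big)\big)&\text{if }\ell\nmid\disc f^*,\\
O(\ell^{-2})&\text{otherwise}.
\end{cases}
\end{equation}

Now consider $H^1(\Q_\ell,\cM_d)$. It is trivial if $\ell\mid d$. If $\ell\nmid d$, its ramified classes give the totally ramified algebras, and these have $v_\ell(\ff_\alpha)=1$. Regard $\lambda$ as a function of $\alpha$. A torsor has a rational point only if it is trivial, so
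\[
\lambda=|H^0(\Q_\ell,\cM_d)|\,\mathbf 1_{\{0\}}-\ur .
\]
The unramified subgroup has order $|H^0(\Q_\ell,\cM_d)|$ and index $|H^0(\Q_\ell,\cM_{d^*})|$, and its annihilator is the unramified subgroup of the dual. Thus for $\ell\nmid d$ the cohomological transform acts by
\begin{equation}
\label{eqn:swap}
\ur\mapsto\ur,\qquad\ram\mapsto\lambda,\qquad\lambda\mapsto\ram .
\end{equation}

\subsection{Functional equations for $\xi(s;m,g)$}
\begin{proof}[Proof of Proposition \ref{prop:fe}]
Let $\phi=\phi_S\lambda_m\lambda_g^2$. It is defined modulo $n_Smg$, where $n_S$ is fixed. By \eqref{eqn:xi} and \eqref{eqn:torsor},
\[
\xi^\pm(s,\hat\phi)=\sum_{\pm d>0}\frac{|d|^{-s}}{2|H^0(\Q,\cM_d)|}\sum_\alpha\prod_\ell W_\ell(\alpha),
\qquad W_\ell(\alpha)=u^{v_\ell(\ff_\alpha)}\eta_\ell(A_\alpha,\hat\phi_\ell).
\]
For $\ell\nmid M$ the constant term of $W_\ell$, as a power series in $u$, is $\ur$. Hence, for fixed $d$, Theorem \ref{thm:poisson} applies to the coefficient of each $j^{-2s}$. We compute $\widehat W_\ell$ in the four cases, using Lemma \ref{lem:local}.

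(1) Let $\ell\nmid M$. If $\ell\nmid d$, then
\[
W_\ell=\kappa\big((1+u^2)\ur+u(\lambda+\ram)\big),
\]
which is preserved by \eqref{eqn:swap}. If $\ell\mid d$, both cohomology groups are trivial and both algebras are partially ramified. In either case $\widehat W_\ell(\beta)=u^{v_\ell(\ff_\beta)}\eta_\ell(A_\beta)$.

(2) Let $\ell\mid m$. If $\ell\nmid d$, then \eqref{eqn:hat1} and \eqref{eqn:swap} give
\begin{align*}
W_\ell&=\ell^{-1}u\kappa\big(\ram+(u+\ell u^2)\ur+\ell u^3\lambda\big),\\
\widehat W_\ell&=\ell^{-1}u\kappa\big(\lambda+(u+\ell u^2)\ur+\ell u^3\ram\big).
\end{align*}
If $\ell\mid d$, then $\widehat W_\ell=W_\ell=\ell^{-1}u\kappa(1+\ell u^2)$. In either case
\[
\widehat W_\ell(\beta)=\ell^{-1-2s}\,u^{v_\ell(\ff_\beta)}\eta'_\ell(A_\beta).
\]

(3) Let $\ell\mid g$ and $|u|\le1/\ell$. By \eqref{eqn:hat2}, the constant term of $W_\ell$ is a multiple of $\ur$ of size $O(\ell^{-2})$. The other terms total $O(|u|/\ell+|u|^2)=O(|u|/\ell)$. So
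\[
\eta_\ell^*(A_\beta):=\ell^2u^{-v_\ell(\ff_\beta)}\widehat W_\ell(\beta)
\]
is $O(1)$ for unramified $\beta$ and $O(\ell)$ for ramified $\beta$.

(4) Let $\ell\in S$. There are finitely many local algebras, and $u^{-v_\ell(\ff_\beta)}\widehat W_\ell(\beta)$ is holomorphic and bounded in the strip. We take this as $\eta^*_\ell(A_\beta)$. At $\ell=3$ we also include $n_S^{4s}|d^*/d|^s$, where $|d^*/d|=3^{\pm1}$ is determined by $A_\beta\otimes\Q_3$.

Each $W_\ell$ is even, so $\widehat W_\ell(\beta)$ depends only on $A_\beta\otimes\Q_\ell$. The transformed series converges absolutely for $\re s>1$, and \eqref{eqn:torsor} turns it into a sum over algebras. Theorem \ref{thm:shintani}(3) now gives \eqref{eqn:fe}, because $(mg)^{4s}m^{-1-2s}g^{-2}=(mg^2)^{2s-1}$.
\end{proof}

\subsection{The reducible algebras}
Heath-Brown \cite[Theorem 2]{HB95} proved that, for $\frac12\le c\le1$,
\begin{equation}
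\label{eqn:HB}
\sum_\chi|L(c+it,\chi)|^4\ll\big(Q(1+|t|)\big)^{1+\eps},
\end{equation}
where $\chi$ runs over the nontrivial real primitive characters of conductor at most $Q$. By convexity this holds uniformly for $c\ge\frac12$. Fix a small $\eps_0>0$ and define
\[
I(n)=\sum_{\chi\bmod n}\int_\R\frac{|L(\frac12+\eps_0+it,\chi)|}{1+t^2}\,dt,
\qquad E(M)=\sum_{e\mid4M}\sum_{j\ge1}\frac{I(ej)}{j^{1+\eps_0}},
\]
where the first sum is over real primitive characters. By \eqref{eqn:HB}, $\sum_{n\le Q}I(n)^4\ll Q^{1+\eps}$. H\"older's inequality and the divisor bound give
\[
\sum_{e\le Q}\Big(\frac1J\sum_{j\le J}I(ej)\Big)^4\ll Q(QJ)^\eps.
\]
Summing over dyadic $J$ with $\eps<\eps_0$, and then over $e\mid4M$, we obtain
\begin{equation}
\label{eqn:E}
\sum_{M\le Q}E(M)^4\ll Q^{1+\eps}.
\end{equation}

\begin{lem}
\label{lem:red}
Let $M$ be squarefree and divisible by $6$. Let $w_\ell(A)=\eta_\ell$ for $\ell\nmid M$. For $\ell\mid M$ and reducible $A$, suppose that $w_\ell(A)$ depends only on $A\otimes\Q_\ell$ and is holomorphic and $O(1)$ in $\frac12\le\re s\le2$. Then
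\[
\sum_{\substack{A\ \mathrm{reducible}\\ \pm D_A>0}}\frac{\prod_\ell w_\ell(A)}{|\Aut A|\,|D_A|^s}
\]
continues to $\frac12<\re s\le2$, with polynomial growth and at most a simple pole at $s=1$. On $\re s=\frac12+\eps_0$, the integral of its absolute value against $dt/(1+t^2)$ is $O(M^\eps E(M))$.
\end{lem}

\begin{proof}
Write $A=\Q\times\Q(\sqrt d)$. The single term $d=1$ is holomorphic and $O(M^\eps)$, so we may replace $|\Aut A|$ by $2$ throughout. Write $d=d_0d_1$, with $d_0\mid4M$ and with $d_1$ positive, squarefree, and prime to $M$. There are $O(M^\eps)$ choices of $d_0$; fix one. The condition that $d$ be fundamental and the product $\prod_{\ell\mid M}w_\ell(A)$ depend only on $d_1$ in $(\Z/4M\Z)^\times$ modulo squares. We expand them in real characters $\psi(d_1)$ modulo $4M$, with holomorphic coefficients of total size $O(M^\eps)$.

For $\ell\nmid M$ put $\varrho_\ell=1+u+u^2$. By \eqref{eqn:eta},
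\[
\eta_\ell=\kappa\varrho_\ell\Big(1+\chi_d(\ell)\frac u{\varrho_\ell}\Big)\cdot
\begin{cases}(1+u)/\varrho_\ell&\text{if }\ell\mid d_1,\\ 1&\text{otherwise}.\end{cases}
\]
The product of the $\kappa\varrho_\ell$ converges absolutely for $\re s>\frac12$, and $(1+u)/\varrho_\ell=1+O(\ell^{-2})$ there. The product of the middle factors is $\sum_jb_j(s)\chi_d(j)$, taken over squarefree $j$ prime to $M$, with $b_j(s)\ll j^{-2\re s+\eps}$.

For fixed $j$ and $\psi$, the sum over $d_1$ is an Euler product. It equals $L(s,\chi)$ times a holomorphic factor of size $O((Mj)^\eps)$, where $\chi$ is the primitive character inducing $\psi\cdot\big(\frac\cdot j\big)$. This character has conductor $ej$ with $e\mid4M$, and it is trivial only if $j=1$ and $\psi$ is principal. By \eqref{eqn:HB} and H\"older's inequality, the sum over $j>1$ converges locally uniformly in $\re s>\frac12$, with polynomial growth. The last assertion follows from the definition of $E(M)$.
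\end{proof}

\subsection{A summation formula}
Define
\[
T(Y;m,g):=\sum_{\substack{R\text{ a domain}\\ \pm\disc R>0}}
\frac{\phi_S(R)\lambda_m(R)\lambda_g(R)^2}{|\Aut R|}\Psi\Big(\frac{|\disc R|}Y\Big).
\]
This vanishes unless $Y\gg1$. For $\re s\ge\frac12$ we have $\eta_\ell(A,\lambda_\ell^2)\ll1+\ell^2|u|^2\ll1$. Mellin inversion in \eqref{eqn:xi} therefore gives
\begin{equation}
\label{eqn:T}
T(Y;m,g)=\sum_K\frac1{2\pi i}\int_{(c)}\tilde\Psi(s)\frac{Y^s}{|D_K|^s}H_{K,g}(s)\lambda_K(m;s)\,ds,
\end{equation}
where $H_{K,g}$ is independent of $m$, and is holomorphic and $O(g^\eps)$ in $\frac12+\eps\le\re s\le2$. In the same way, the fields in \eqref{eqn:fe} give the reflected sum
\begin{equation}
\label{eqn:Tstar}
T^*(Y;m,g):=\sum_K\frac1{2\pi i}\int_{(c)}\tilde\Psi(1-s)\frac{Y^{1-s}(mg^2)^{2s-1}}{|D_K|^s}H^*_{K,g}(s)\lambda_K(m;s)\,ds .
\end{equation}
Here $H^*_{K,g}$ is the value of $G_K|\Aut K|^{-1}\prod_\ell\eta_\ell^*(K)$ for $m=1$, and in the same strip
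\[
H^*_{K,g}(s)\ll g^\eps h_{K,g}\,|s|^{O(1)}.
\]
In both sums $c=2$ initially, but the contour for each $K$ may be moved separately to any $c\in[\frac12+\eps,2]$. Taking $c=1+\eps$ and using \eqref{eqn:unif}, we find that for $Y\gg1$,
\begin{equation}
\label{eqn:trivial}
T(Y;m,g)\ll Y(Ymg)^\eps,\qquad T^*(Y;m,g)\ll (mg^2)^{1+\eps}.
\end{equation}

\begin{prop}
\label{prop:sum}
There is a constant $C_0$, independent of $m$ and $g$, such that for $Y\gg1$,
\[
T(Y;m,g)=\frac{C_0Y}m+T^*(Y;m,g)+O\Big(\frac{Y^{5/6}g^\eps}{m^{1/3}}+(YM)^\eps Y^{1/2}E(M)\Big),
\]
provided that $\eps_0$ is small in terms of $\eps$.
\end{prop}

\begin{proof}
The sum over all rings is $\frac1{2\pi i}\int_{(2)}\tilde\Psi(s)Y^s\xi(s;m,g)\,ds$. Move the contour to $\re s=-1$ and apply \eqref{eqn:fe}. The fields on the right of \eqref{eqn:fe} give $T^*$. For the reducible algebras on the right we apply Lemma \ref{lem:red} and move to $\re s=\frac12+\eps_0$. No residue arises, since $G(1)=0$, and the integral is within the second error term. The reducible algebras on the left contribute, by the same lemma, a multiple of $Y$ and an error of the same size.

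Next consider the pole at $5/6$. For fixed $f_0$, the events $f(x,1)\equiv0$ with $x\in\F_\ell$ are pairwise independent and have probability $1/\ell$. There is a root at infinity exactly when $\ell\mid f_0$. Hence $\mathfrak c_\ell(\lambda_\ell)=\ell^{-1/3}$ and $0\le\mathfrak c_\ell(\lambda_\ell^2)\le2$, which gives the first error term.

We have proved the formula with some coefficient of $Y$. To identify it, fix $m$ and $g$, let $Y\to\infty$, and compare with \eqref{eqn:davenport}. By \eqref{eqn:hat1} and \eqref{eqn:hat2}, $\mathbb E(\lambda_\ell)=1/\ell$ and $\mathbb E(\lambda_\ell^2)=1$, so the coefficient is $C_0/m$.
\end{proof}

\section{The Large Sieve for Cubic Fields}
\label{sec:sieve}
\begin{thm}
\label{thm:sieve}
Let $X,N\ge1$, and let $a_n$ be complex numbers supported on squarefree $n\le N$. Then
\[
\sum_{|D_K|\le X}\Big|\sum_na_n\lambda_K(n)\Big|^2\ll(XN)^\eps\big(X+X^{1/2}N^{4/3}\big)\|a\|^2 .
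\]
\end{thm}

We first bound high moments of long sums. We then prove the inequality for orders of large discriminant, and pass from orders to fields.

\subsection{High moments}
The case $k=1$ of the next lemma is the Rankin--Selberg large sieve \cite{DK,BTZ}. We include its short proof in our setting.

\begin{lem}
\label{lem:RS}
Fix $k\ge1$, and let $b_n$ be supported on squarefree $n\le N$. Then
\[
\sum_{|D_K|\le Z}\Big|\sum_nb_n\lambda_K(n)\Big|^{2k}\ll_k(ZN)^\eps(N^k+Z^3)\|b\|^{2k}.
\]
\end{lem}

\begin{proof}
Let $\lambda_{K,K'}(n)$ be the coefficients of $L(s,\rho_K\otimes\rho_{K'})$. The coefficient of $p^{-js}/j$ in its logarithm is the mean of the product of the real characters $\operatorname{tr}\rho_K$ and $\operatorname{tr}\rho_{K'}$ over a coset of inertia. As a matrix in $K,K'$ this is positive semidefinite. By the Schur product theorem, so is each matrix $(\lambda_{K,K'}(n))$. For prime $n$ this matrix dominates $(\lambda_K(n)\lambda_{K'}(n))$ by the Cauchy--Schwarz inequality. Taking Schur products extends the domination to squarefree $n$. By duality, the case $k=1$ thus reduces to bounding the norm of the matrix
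\[
\Big(\sum_n\lambda_{K,K'}(n)e^{-n/N}\Big)_{K,K'} .
\]

Its diagonal entries are $O(N^{1+\eps})$. If $K\ne K'$, then $\rho_K\otimes\rho_{K'}$ has no trivial constituent. Subgroups of $S_3\times S_3$ are monomial, so its $L$-function is entire. The conductor is at most $(D_KD_{K'})^2\le Z^4$. Mellin inversion and the convexity bound on $\re s=\eps$ show that the entry is $O(Z^2(ZN)^\eps)$. Since there are $O(Z)$ fields, the case $k=1$ follows.

For general $k$, expand the $k$th power as a sum over $n_1,\dots,n_k$. Let $v_i$ be the product of the primes of $n_i$ that divide some other $n_j$. For fixed $v=(v_1,\dots,v_k)$ the sum has the form
\[
\prod_i\lambda_K(v_i)\sum_nc_v(n)\lambda_K(n),
\]
where $c_v$ is supported on squarefree $n\le N^k$ and $\|c_v\|\ll N^\eps\prod_i\|b^{(v_i)}\|$. By Minkowski's inequality and the case $k=1$, it suffices to show that
\[
\sum_v\prod_i\|b^{(v_i)}\|\ll N^\eps\|b\|^k .
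\]
Write $v_i=\prod_{I\ni i}x_I$, where $x_I$ is the product of the primes that divide exactly the $v_j$ with $j\in I$. Only sets with $|I|\ge2$ occur, so each variable $x_I$ appears in at least two factors. Apply H\"older's inequality to one variable at a time, and bound the $\ell^{|I|}$ norm by the $\ell^2$ norm. The sum is then at most $N^\eps(\sum_v\|b^{(v)}\|^2)^{k/2}$, and \eqref{eqn:div} finishes the proof.
\end{proof}

\subsection{Orders of large discriminant}
\begin{prop}
\label{prop:orders}
Let $a_n$ be supported on squarefree $n\le N$ prime to $6$. If $Y\ge N^{8/3}$, then
\[
\sum_{\substack{R\ \mathrm{a\ domain}\\ Y/2\le|\disc R|\le4Y}}\Big|\sum_na_n\lambda_n(R)\Big|^2\ll Y^{1+\eps}\|a\|^2 .
\]
\end{prop}

\begin{proof}
Take $S=\{2,3\}$, $\phi_S=1$, and $\Psi\ge0$ equal to $1$ on $[\frac12,4]$. Since $|\Aut R|\le3$, it suffices to bound, for each sign,
\[
\sum_{n,n'}a_n\overline{a_{n'}}\,T(Y;m,g),\qquad g=(n,n'),\quad m=nn'/g^2 .
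\]
Insert Proposition \ref{prop:sum}. By the Cauchy--Schwarz inequality and \eqref{eqn:div},
\[
\sum_{n,n'}|a_na_{n'}|m^{-\theta}\ll N^\eps\|a\|^2\sum_{j\le N}j^{-2\theta}.
\]
So the terms in $Y$ and $Y^{5/6}$ contribute $O(N^\eps(Y+Y^{5/6}N^{1/3})\|a\|^2)$. Each value of $M\le6N^2$ comes from $O(N^\eps)$ pairs. By the Cauchy--Schwarz inequality and \eqref{eqn:E}, the last error term contributes $O(Y^{1/2+\eps}N\|a\|^2)$. Both bounds are acceptable.

It remains to treat $T^*$. Note that $mg^2=nn'$. We remove the condition $(n/g,n'/g)=1$ by M\"obius inversion, with a variable $e$. For given $K$ and $s$, the sum over $n,n'$ in \eqref{eqn:Tstar} becomes
\begin{equation}
\label{eqn:factored}
\sum_{g,e}\mu(e)\lambda_K(e;s)^2H^*_{K,g}(s)\,B_{ge}(K)B'_{ge}(K),
\end{equation}
where
\[
B_v(K)=\sum_na_{vn}(vn)^{2s-1}\lambda_K(n;s)
\]
and $B_v'$ is defined with $\bar a$ in place of $a$. By \eqref{eqn:close},
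\[
|B_v(K)|\ll\sum_{j\le N}j^{-1+\eps}\Big|\sum_na_{vjn}(vjn)^{2s-1}\lambda_K(n)\Big| .
\]
On $\re s=c$, Minkowski's inequality and Lemma \ref{lem:RS} with $k=4$ give
\[
\Big(\sum_{|D_K|\le Z}|B_v(K)|^8\Big)^{1/8}\ll(ZN)^\eps N^{2c-1}(N^4+Z^3)^{1/8}\|a^{(v)}\|,
\]
and likewise for $B_v'$. Now apply H\"older's inequality to \eqref{eqn:factored} with exponents $\frac43,8,8$, and use \eqref{eqn:unif} and \eqref{eqn:div}. The fields with $Z/2<|D_K|\le Z$ contribute
\[
\ll(ZN)^\eps\,\frac Y{N^2}\Big(\frac{N^4}{YZ}\Big)^c\big(Z^{3/4}N+Z^{3/2}\big)\|a\|^2 .
\]
For $Z\le N^{4/3}$ take $c=\frac12+\eps$. The coefficient of $\|a\|^2$ is then
\[
\ll Y^{1/2+\eps}(Z^{1/4}N+Z)\ll Y^{1/2+\eps}N^{4/3}\le Y^{1+\eps}.
\]
For $Z>N^{4/3}$ take $c=2$. Since $N^4/Y\le N^{4/3}$, the coefficient is $O(YZ^\eps(N^{4/3}/Z)^{1/2})$. Summing over dyadic $Z$ completes the proof.
\end{proof}

\subsection{From orders to fields}
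\begin{proof}[Proof of Theorem \ref{thm:sieve}]
By separating the four values of $(n,6)$ and summing dyadically, we may assume that $n$ is prime to $6$ and that $X/2<|D_K|\le X$. Write $P(R)=\sum_na_n\lambda_n(R)$. Let $\Delta$ be the least constant such that
\[
\sum_K|P(\mathcal O_K)|^2\le\Delta\|a\|^2
\]
for all such sequences $a$. Fix a small $\eps_1>0$ and assume, as we may, that $XN$ is large in terms of $\eps_1$. Put
\[
B=\max\big((XN)^{\eps_1},\,N^{4/3}X^{-1/2}\big),
\]
and let $\cP$ be the set of primes in $(B,2B]$.

Call $K$ exceptional if $\sum_{\ell\in\cP}\lambda_K(\ell)\le-\frac12|\cP|$. By Lemma \ref{lem:RS} with $k\ge3/\eps_1$, the number of exceptional fields is
\[
\ll(XN)^\eps(B^k+X^3)|\cP|^{-k}\ll(XN)^{2\eps}.
\]
Together they contribute $O((XN)^\eps N\|a\|^2)$, by the trivial bound.

Every other field has $\sum_{\ell\in\cP}(1+\lambda_K(\ell))\ge\frac12|\cP|$ orders with index in $\cP$, and at most three of each index. If $R$ has index $\ell$, then $|\lambda_\ell(R)|\le2$, and $\lambda_n(R)=\lambda_K(n)$ for $\ell\nmid n$. Hence
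\[
|P(\mathcal O_K)|^2\ll|P(R)|^2+\Big|\sum_na_{\ell n}\lambda_K(n)\Big|^2 .
\]
Sum this over the non-exceptional fields and their orders. Proposition \ref{prop:orders} applies to the first term with $Y=XB^2\ge N^{8/3}$. The second term contributes at most $3\Delta\sum_\ell\|a^{(\ell)}\|^2\ll\Delta\|a\|^2\log2N$. Therefore
\[
\Delta\ll(XN)^\eps(XB+N)+\frac{\log2N}{|\cP|}\,\Delta .
\]
The last term can be absorbed on the left. Since $XB+N\ll X(XN)^{\eps_1}+X^{1/2}N^{4/3}$, the theorem follows.
\end{proof}

\section{The Support of the One-Level Density}
\label{sec:support}
Write $\Lambda_K(n)$ and $\mu_K(n)$ for the coefficients of $-L'/L(s,\rho_K)$ and $1/L(s,\rho_K)$. We first bound prime sums in absolute value, on average over fields. The summation formula will let us apply this bound only to fields of small discriminant.

\subsection{Sums over primes}
\begin{prop}
\label{prop:primes}
Let $Z,P\ge1$, and let $U$ be smooth and supported in $[\frac12,2]$. For some $k$ depending only on $\eps$,
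\[
\sum_{|D_K|\le Z}\Big|\sum_n\frac{\Lambda_K(n)}{\sqrt n}U\Big(\frac nP\Big)\Big|
\ll\|U\|_{C^k}(ZP)^\eps\big(Z^{10/9}+Z^{1/2}P^{11/16}\big).
\]
\end{prop}

\begin{proof}
The trivial bound $ZP^{1/2}$ suffices unless $Z^{2/9}\le P\le Z^{8/3}$, so assume this. We suppress factors $Z^\eps$.

Say that a function $F$ of $K$ has \emph{length} $N$ if
\[
F(K)=\sum_{n_1\cdots n_r\le N}b(n_1,\dots,n_r)\frac{\nu_1(n_1)\cdots\nu_r(n_r)}{\sqrt{n_1\cdots n_r}},
\]
where $r$ is bounded, each $\nu_i$ is $\lambda_K$ or $\mu_K$, and $b\ll1$ is independent of $K$. Lengths multiply under products, and all lengths below are $Z^{O(1)}$. Put $\|F\|^2=Z^{-1}\sum_{|D_K|\le Z}|F(K)|^2$.

Remove from each $n_i$ its part $v_i$ supported on the primes whose square divides $n_1\cdots n_r$. For fixed $v_1,\dots,v_r$, what remains is a sum of $\lambda_K(n)n^{-1/2}$ over squarefree $n\le N$, with divisor-bounded coefficients independent of $K$. The product $v=v_1\cdots v_r$ is powerful, and the sum of $v^{-1/2}$ over powerful $v\le N$ is $O(\log2N)$. Thus Minkowski's inequality, Theorem \ref{thm:sieve}, and Lemma \ref{lem:RS} give
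\begin{equation}
\label{eqn:two}
\|F\|\ll1+Z^{-1/4}N^{2/3},\qquad\|F\|^2\ll N/Z+Z^2 .
\end{equation}

We now use Heath-Brown's identity \cite{HB82}. Write $L=L(s,\rho_K)$ and $L_0=\sum_{n\le(2P)^{1/6}}\mu_K(n)n^{-s}$. Then
\[
-\frac{L'}L=\sum_{j=1}^6(-1)^j\binom6jL'L^{j-1}L_0^j-\frac{L'}L(1-LL_0)^6,
\]
and the last term has no coefficient with $n\le2P$. Divide the variables dyadically, using smooth cutoffs for those coming from $L$ and $L'$, and separate them by Mellin inversion of $U$. We are left with $O(\log^{12}2P)$ integrals, against $|\tilde U(it)|\,dt$, of products of at most twelve factors. The lengths $N_i$ of the factors satisfy $\prod_iN_i\ll P$. Those coming from $L_0$ are $O(Z^{4/9})$.

Any other factor has the form $F(K)=\sum_n\lambda_K(n)n^{-1/2}U_0(n/N)$, where $U_0$ is smooth and its derivatives grow polynomially in $t$. Suppose that $N>Z^{1/2}$. The functional equation reads
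\[
L(\tfrac12+z,\rho_K)=|D_K|^{-z}\gamma(z)L(\tfrac12-z,\rho_K),
\]
where $\gamma$ depends only on the sign of $D_K$, is holomorphic of polynomial growth for $\re z\le0$, and has modulus one on $\re z=0$. Hence for any large $C$,
\[
F(K)=\sum_n\frac{\lambda_K(n)}{\sqrt n}\cdot\frac1{2\pi i}\int_{(-C)}\tilde U_0(z)\gamma(z)\Big(\frac{nN}{|D_K|}\Big)^z dz .
\]
The terms with $n>Z^{1+\eps}/N$ are negligible. For the others we move to $\re z=0$. This bounds $|F(K)|$ by an average of absolute values of functions of length $Z^{1+\eps}/N$. All losses in $t$ are polynomial and are absorbed by $\tilde U(it)$.

It therefore suffices to bound $\sum_{|D_K|\le Z}\prod_i|F_i(K)|$ when $2\le N_i\ll Z^{1/2+\eps}$ and $\prod_iN_i\ll PZ^\eps$. For a set $I$ of indices, write $F_I=\prod_{i\in I}F_i$ and $N_I=\prod_{i\in I}N_i$. We consider two cases.

\smallskip
\emph{Case 1: there is a set $I$ with $N_I\ge Z^{3/8}$ and $N_{I^c}\ge Z^{3/8}$.} By \eqref{eqn:two}, the sum is at most
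\[
Z\|F_I\|\,\|F_{I^c}\|\ll Z^{1/2}P^{2/3}.
\]

\emph{Case 2: there is no such set.} Among the sets with $N_I<Z^{3/8}$, choose one with $N_I$ largest. Then $\|F_I\|\ll1$. If $I^c$ has at most one element, then $\|F_{I^c}\|\ll Z^{1/12}$ and the sum is $O(Z^{13/12})$.

Otherwise choose $j\in I^c$ with $N_j$ smallest, and put $J=I^c\setminus\{j\}$. By maximality $N_IN_j\ge Z^{3/8}$. As we are not in Case 1, this forces $N_J<Z^{3/8}$. Hence
\[
\|F_J\|\ll1,\qquad N_j\le N_J\le N_I,\qquad N_JN_j^9\le(N_IN_JN_j)^{10/3}\ll P^{10/3}.
\]
By H\"older's inequality and the second bound in \eqref{eqn:two}, the sum is at most
\[
Z\|F_I\|\,\|F_J\|^{8/9}\|F_JF_j^9\|^{1/9}\ll Z\big(P^{10/3}/Z+Z^2\big)^{1/18}\ll Z^{17/18}P^{5/27}+Z^{10/9}.
\]

Finally put $Q=\max(Z^{1/9},P^{1/8})$. After division by $Z^{1/2}$, the four bounds obtained are at most $Q^{16/3}$, $Q^{21/4}$, $Q^{148/27}$, and $Q^{11/2}$. The last is the largest, and it gives the proposition.
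\end{proof}

\subsection{The sieve to maximal orders}
Let $\cF$ be defined by a sign and by the conditions $K\otimes\Q_\ell\in\Sigma_\ell$ for $\ell\in S$, where each $\Sigma_\ell$ is a nonempty set of \'etale cubic algebras. We may assume that $2,3\in S$. For $\ell\in S$, take $\phi_\ell$ to be the indicator function of the maximal orders of the algebras in $\Sigma_\ell$. For $p\notin S$ and $i=0,1,2$, put
\[
\mathcal A_i(p)=\sum_{K\in\cF}\frac{\lambda_K(p)^i}{|\Aut K|}\Psi\Big(\frac{|D_K|}X\Big).
\]
Let $T_0$, $T_1$, and $T_2$ denote $T(Y;q,1)$, $T(Y;pq,1)$, and $T(Y;q,p)$, where $Y=X/(qr)^2$.

\begin{lem}
\label{lem:maximal}
With $q$ and $r$ running over the squarefree integers prime to $p$ and to $S$,
\[
\mathcal A_i(p)=\sum_{qr\ll X^{1/2}}\mu(q)\mu(r)\,T_i+O(X/p^2).
\]
\end{lem}

\begin{proof}
Write $T_i$ as a Mellin integral on $\re s=2$ using \eqref{eqn:xi}, and sum over $q$ and $r$. At each $\ell\notin S\cup\{p\}$ the local factor becomes $(1-u)(\eta_\ell-u\eta'_\ell)$, which is $1$ by \eqref{eqn:switch}. So the sum counts the orders of index $p^j$ in fields of $\cF$, weighted by $\lambda_p^i$. The term $j=0$ is $\mathcal A_i(p)$.

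For $j\ge1$ there are $O(Xp^{-2j})$ fields to consider. In each, the total absolute weight of the orders of index $p^j$ is at most the coefficient of $u^j$ in $(4+p^2u^2)(1+u)^2\kappa$. At $u=p^{-2}$, the nonconstant terms of this series total $O(p^{-2})$.
\end{proof}

\subsection{The one-level density}
\begin{thm}
\label{thm:main}
Let $\cF$ and $\Psi$ be as in \eqref{eqn:density}, and let $\Phi$ be an even Schwartz function with $\hat\Phi$ supported in $(-\frac8{11},\frac8{11})$. Then
\[
\cD(X;\Phi)=\hat\Phi(0)-\frac12\int_{-1}^1\hat\Phi(y)\,dy+O\Big(\frac{\log\log X}{\log X}\Big).
\]
\end{thm}

\begin{proof}
Let $\hat\Phi$ be supported in $[-\sigma,\sigma]$, with $\sigma<8/11$. For $|D_K|\asymp X$, the explicit formula \cite[Theorem 5.12]{IK} gives
\begin{equation}
\label{eqn:explicit}
\sum_{\gamma_K}\Phi\Big(\frac{\gamma_K\log X}{2\pi}\Big)
=\hat\Phi(0)-\frac2{\log X}\sum_n\frac{\Lambda_K(n)}{\sqrt n}\hat\Phi\Big(\frac{\log n}{\log X}\Big)+O\Big(\frac1{\log X}\Big).
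\end{equation}
The sum over $n$ is $O(X^{\sigma/2})$ and there are $O(X^{1/2})$ cyclic fields, so we may weight each field by $1/|\Aut K|$. The terms $n=p^j$ with $j\ge3$ or $p\in S$ contribute $O(1)$ to that sum.

We begin with the squares of primes. If $p\nmid D_K$, the character table of $S_3$ gives
\[
\Lambda_K(p^2)=\big(2+2\lambda_K(p)-\lambda_K(p)^2\big)\log p .
\]
Using this formula also for $p\mid D_K$ changes the sum by $O(\log\log X)$. We estimate $\mathcal A_0+2\mathcal A_1-\mathcal A_2$ by Lemma \ref{lem:maximal}. When $Y\le qp^2$ we use \eqref{eqn:trivial}. When $Y>qp^2$ we use Proposition \ref{prop:sum}. The main terms then combine to $2C_0Y/(pq)$, and \eqref{eqn:E} gives $E(M)\ll Y^{1/4+\eps}$. Since $\min(Y,qp^2)\le Y^{2/3}(qp^2)^{1/3}$, summing over $q$ and $r$ yields
\[
\mathcal A_0(p)+2\mathcal A_1(p)-\mathcal A_2(p)\ll X/p+X^{5/6+\eps}+X^{2/3+\eps}p^{2/3}.
\]
Multiplied by $(\log p)/p$ and summed over $p\le X^{4/11}$, this is $O(X)$. So on average we may replace $\Lambda_K(p^2)$ by $\log p$. By Mertens' theorem, the squares contribute
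\[
-\frac12\int_{-1}^1\hat\Phi(y)\,dy+O\Big(\frac{\log\log X}{\log X}\Big)
\]
to the average of \eqref{eqn:explicit}.

For the primes we use a smooth dyadic partition of unity. Let $1\le P\le2X^\sigma$ and $c_p=p^{-1/2}(\log p)U(p/P)$, where $U$ is supported in $[\frac12,2]$ and has uniformly bounded derivatives. It suffices to prove that
\begin{equation}
\label{eqn:goal}
\sum_{p\notin S}c_p\,\mathcal A_1(p)\ll XP^{-1/2}+X^{\theta}
\end{equation}
for some $\theta<1$ depending only on $\sigma$, since the sum over dyadic $P$ is then $O(X)$.

Apply Lemma \ref{lem:maximal}; its error term contributes $O(XP^{-3/2})$. For each pair $q,r$ we use \eqref{eqn:T} if $Y\le Pq$, and Proposition \ref{prop:sum} if $Y>Pq$. By \eqref{eqn:E}, the terms of that proposition other than $T^*$ contribute in all
\[
\ll XP^{-1/2}+X^{5/6}P^{1/6}+X^{1/2+\eps}P^{1/2},
\]
which is acceptable.

What remains is $\sum_pc_pT(Y;pq,1)$ when $Y\le Pq$ and $\sum_pc_pT^*(Y;pq,1)$ when $Y>Pq$. Put
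\[
Z_1=\min\big(Y,(Pq)^2/Y\big),\qquad Z_0=(XP^2)^{1/3}.
\]
Then $Z_1\le Y^{2/3}\big((Pq)^2/Y\big)^{1/3}\le Z_0$. In both cases, by \eqref{eqn:T} and \eqref{eqn:Tstar}, the fields with $Z/2<|D_K|\le Z$ contribute at most
\[
X^\eps\Big(\frac YZ\Big)^{1/2}\Big(\frac{Z_1}Z\Big)^{c-1/2}
\]
times the integral over $\re s=c$, against a rapidly decreasing function, of
\[
\sum_{|D_K|\le Z}\Big|\sum_{p\notin S,\ p\nmid qr}c_p\,(p/P)^{w}\lambda_K(p;s)\Big|.
\]
Here $w=0$ in the first case and $w=2s-1$ in the second. In the inner sum we replace $\lambda_K(p;s)$ by $\lambda_K(p)$ using \eqref{eqn:close}, restore the omitted primes, and add the prime powers. This changes it by $O(\log X)$. Proposition \ref{prop:primes} now applies, with polynomial dependence on $s$, and bounds the contribution by
\[
(XZ)^\eps\,Y^{1/2}\Big(\frac{Z_0}Z\Big)^{c-1/2}\big(Z^{11/18}+P^{11/16}\big).
\]
Take $c=\frac12+\eps$ for $Z\le Z_0$ and $c=2$ for $Z>Z_0$. We sum over dyadic $Z$, and then over $q$ and $r$, using $Y^{1/2}=X^{1/2}/(qr)$. The total is
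\[
\ll X^{1/2+\eps}\big(Z_0^{11/18}+P^{11/16}\big)\ll X^{(19+11\sigma)/27+\eps}+X^{(8+11\sigma)/16+\eps}.
\]
Both exponents are less than $1$ when $\sigma<8/11$ and $\eps$ is small. This proves \eqref{eqn:goal} and the theorem.
\end{proof}

\begin{rem*}
Since $\gamma_K$ may be complex, the terms of \eqref{eqn:density} need not be positive when $\Phi\ge0$ on $\R$. Thus Theorem \ref{thm:main} does not by itself give an unconditional proportion of nonvanishing. The proof also uses the smoothness of $\Psi$.
\end{rem*}

\subsection{Examples}
The first example checks the reflection \eqref{eqn:swap}. Take $d=1$ and a prime $p\ge5$. Let $W_p=\ram$, and $W_\ell=\ur$ for $\ell\ne p$. The left side of Theorem \ref{thm:poisson} is $\frac23$ times the number of cyclic cubic fields of conductor $p$. On the right, $\beta$ lies in $\Q^\times/(\Q^\times)^3$ and must be a unit at every prime, so only the trivial class survives. Its algebra is $\Q\times\Q(\sqrt{-3})$, and the right side equals
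\[
\tfrac13\lambda_{\Q\times\Q(\sqrt{-3})}(p)=\tfrac13\big(1+\chi_{-3}(p)\big).
\]
As expected, there is one such field if $p\equiv1\pmod3$ and none otherwise.

The second example locates the limit of the method. Write $X=Q^{11}$, and take $P=Q^8$, $q\asymp Q$, and $r=1$. Then $Y$ and $(Pq)^2/Y$ are both of size $Q^9$, so the functional equation does not shorten the sum over fields. If the prime sum splits into three factors of length $Q^{8/3}$, we are in Case 2 of Proposition \ref{prop:primes}, which gives $Q^{10+\eps}$ for each $q$. The sum over $q$ is then $X^{1+\eps}$. To enlarge the support by this method, one would have to improve the estimate for this configuration.

\begin{thebibliography}{99}

\bibitem{Ahl} V.~Ahlquist, \emph{Averages of Artin characters and their relation to the Davenport--Heilbronn theorem}, arXiv:2610.01837.

\bibitem{BBP} K.~Belabas, M.~Bhargava, and C.~Pomerance, \emph{Error estimates for the Davenport--Heilbronn theorems}, Duke Math. J. 153 (2010).

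\bibitem{BST} M.~Bhargava, A.~Shankar, and J.~Tsimerman, \emph{On the Davenport--Heilbronn theorems and second order terms}, Invent. Math. 193 (2013).

\bibitem{BTZ} F.~Brumley, J.~Thorner, and A.~Zaman, \emph{Zeros of Rankin--Selberg $L$-functions at the edge of the critical strip}, J. Eur. Math. Soc. 24 (2022).

\bibitem{CFLS} P.~J. Cho, D.~Fiorilli, Y.~Lee, and A.~S\"odergren, \emph{Omega results for cubic field counts via lower-order terms in the one-level density}, arXiv:2102.08077.

\bibitem{CK} P.~J. Cho and H.~H. Kim, \emph{Low lying zeros of Artin $L$-functions}, Math. Z. 279 (2015).

\bibitem{DW} B.~Datskovsky and D.~J. Wright, \emph{The adelic zeta function associated to the space of binary cubic forms. II: Local theory}, J. Reine Angew. Math. 367 (1986).

\bibitem{DH} H.~Davenport and H.~Heilbronn, \emph{On the density of discriminants of cubic fields. II}, Proc. Roy. Soc. London Ser. A 322 (1971).

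\bibitem{DK} W.~Duke and E.~Kowalski, \emph{A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations}, Invent. Math. 139 (2000).

\bibitem{HB82} D.~R. Heath-Brown, \emph{Prime numbers in short intervals and a generalized Vaughan identity}, Canad. J. Math. 34 (1982).

\bibitem{HB95} D.~R. Heath-Brown, \emph{A mean value estimate for real character sums}, Acta Arith. 72 (1995).

\bibitem{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.

\bibitem{KS} N.~M. Katz and P.~Sarnak, \emph{Zeroes of zeta functions and symmetry}, Bull. Amer. Math. Soc. 36 (1999).

\bibitem{Li} X.~Li, \emph{Moments of quadratic twists of modular $L$-functions}, Invent. Math. 237 (2024).

\bibitem{Liu} B.~Liu, \emph{Zero-free half-planes for Hecke $L$-functions over number fields and Quasi-Riemann Hypothesis}, arXiv:2610.26835.

\bibitem{Nak} J.~Nakagawa, \emph{On the relations among the class numbers of binary cubic forms}, Invent. Math. 134 (1998).

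\bibitem{OD} E.~M. O'Dorney, \emph{Reflection theorems for number rings}, Ph.D. thesis, Princeton University, 2021.

\bibitem{Ohno} Y.~Ohno, \emph{A conjecture on coincidence among the zeta functions associated with the space of binary cubic forms}, Amer. J. Math. 119 (1997).

\bibitem{SST1} A.~Shankar, A.~S\"odergren, and N.~Templier, \emph{Sato--Tate equidistribution of certain families of Artin $L$-functions}, Forum Math. Sigma 7 (2019).

\bibitem{SST} A.~Shankar, A.~S\"odergren, and N.~Templier, \emph{Central values of zeta functions of non-Galois cubic fields}, arXiv:2107.10900.

\bibitem{Shi} T.~Shintani, \emph{On Dirichlet series whose coefficients are class numbers of integral binary cubic forms}, J. Math. Soc. Japan 24 (1972).

\bibitem{TT} T.~Taniguchi and F.~Thorne, \emph{Orbital $L$-functions for the space of binary cubic forms}, Canad. J. Math. 65 (2013).

\bibitem{Yang} A.~Yang, \emph{Distribution problems associated to zeta functions and invariant theory}, Ph.D. thesis, Princeton University, 2009.

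\end{thebibliography}

\end{document}
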